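\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\AAA}{\mathfrak A}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\Sb}{\mathbb S}
\newcommand{\Db}{\mathbb D}
\newcommand{\Ub}{\mathbb U}
\newcommand{\dk}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\def\e{{\rm e}}
\def\i{{\rm i}}
\def\tr{\operatorname{tr}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\dn{|\hskip -1.2pt|\hskip -1.2pt|}
\def\slim{\mathop{\mathrm{s\mbox{-}lim}}}
\def\Lin{L_{\rm in}}
\def\Lout{L_{\rm out}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Adiabatic charge pumping with interacting electrons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
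\begin{abstract}
We study a quantum pump in which the electrons interact, attached to free leads at zero temperature. For weak interactions and pump cycles of finite amplitude we find the adiabatic limit of the many-body scattering operator. After a rescaling of the energy, and up to a phase, it is the second quantization of a loop of unitary matrices, the frozen elastic scattering matrices at the Fermi energy. It follows that the current obeys the formula of B\"uttiker, Pr\^etre and Thomas, and that the distribution of the pumped charge converges, with all its moments, to the one predicted by Levitov and Lesovik.
\end{abstract}

\section{Introduction}\label{intro}

The theory of adiabatic quantum pumps describes transport by means of one object, the $n\times n$ scattering matrix $S$ of the frozen pump at the Fermi energy. As $S$ changes, lead $j$ receives the mean charge \cite{BPT,B}
\begin{equation}\label{bpt}
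dQ_j=\frac{1}{2\pi}(\i\,dS\,S^*)_{jj}\;.
\end{equation}
There are formulas of the same kind for the dissipated energy \cite{AEGS1}, for the noise, and for the whole distribution of the charge \cite{LL,LLL,AK}. Avron, Elgart, Graf, Sadun and Schnee \cite{AEGSS} proved (\ref{bpt}) for independent electrons. The electrons in a quantum dot, however, interact. An incoming electron may leave together with any number of particle-hole pairs, and there is no one-particle dynamics from which to compute $S$. Fermi liquid theory suggests that the formulas nevertheless survive at zero temperature. We prove this for weak interactions, by determining the adiabatic limit of the many-body scattering operator itself.\\

The setting is the following.
\begin{list}{$\bullet$}{\setlength{\leftmargin}{\parindent}}
\item
The {\it pump} consists of $m\ge n$ fermionic modes $c_1,\dots,c_m$. Lead $j$ is a chain with modes $a_{j,x}$, $x=1,2,\dots$. It is attached to the mode $c_j$, which we also write as $d_j$ or $a_{j,0}$. Spin is included in the indices. All modes together generate the CAR algebra $\AAA$, and those of the leads the subalgebra $\AAA_0$. At epoch $s$ the {\it Hamiltonian} is
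\begin{equation}\label{ham}
H(s)=\sum_{l,l'}h_{ll'}(s)c_l^*c_{l'}+\lambda W(s)
-\sum_{j,\,x\ge0}(a_{j,x+1}^*a_{j,x}+a_{j,x}^*a_{j,x+1})
-\mu\sum_{j,\,x\ge1}a_{j,x}^*a_{j,x}\;.
\end{equation}
Here $|\mu|<2$, and energies are counted from the Fermi energy. The one-particle Hamiltonian $h_0$ of the detached leads has spectrum $B=[-2-\mu,2-\mu]$, parametrized by $E=-2\cos k-\mu$ with $0\le k\le\pi$. For $\Im z>0$ let $\zeta(z)$ be the root of $\zeta+\zeta^{-1}=-z-\mu$ in the unit disc. It extends continuously to the real axis, equals $\e^{\i k}$ on $B$, and is real off $B$. Let $\iota:\C^n\to\C^m$ be the inclusion of the first $n$ coordinates and $P=\iota\iota^*$. We assume:
\begin{enumerate}
\item[(A1)] $h(s)$ is a Hermitian matrix and $W(s)$ is a self-adjoint polynomial in the $c_l,c_l^*$ which conserves the particle number. Both are smooth in $s$.
\item[(A2)] $H(s)=H(0)$ for $s\notin[0,1]$.
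\item[(A3)] $\det(E-h(s)+\zeta(E)P)\ne0$ for all $E,s\in\R$.
\end{enumerate}
A3 says that for $\lambda=0$ the frozen pump has neither eigenvalues nor threshold resonances. An example is the Anderson model: a level of energy $E_d(s)$ with $W=n_\uparrow n_\downarrow$, coupled with amplitudes $t_j(s)$ to contact sites $d_j$ of energy $-\mu$. There A3 holds if $0<\sum_j|t_j|^2<2-|E_d+\mu|$, the sum being over the leads of one spin.

\item
The {\it dynamics} $A(t)=\alpha^t(A)$ on $\AAA$ is the Heisenberg evolution generated by $H(\eps t)$, with $\alpha^0$ the identity. The frozen dynamics, generated by $H(s)$ at fixed $s$, is $\alpha_s^t$. Its ground state, which will be seen to be unique, is $\omega_s$. The system starts in $\omega_0$. The free dynamics on $\AAA_0$ is $\tau^t(a(f))=a(\e^{\i th_0}f)$.

\item
In the spectral representation of $h_0$ the site $(j,x)$ is the function $\phi_x(E)=\sin(kx)/\sqrt{\pi\sin k}$ in the $j$-th component. We set $\phi_x=0$ off $B$, and $g=\phi_1$. It is convenient to enlarge the one-particle space from $L^2(B,\C^n)$ to $L^2(\R,\C^n)$; the added modes are coupled to nothing. We write $a(f)=\sum_j\int\overline{f_j(E)}a_j(E)dE$. Let $\rho$ be the projection onto $E<0$ and $\FF$ the Fock space built on the {\it Fermi sea} $\Omega$. Thus $\Omega$ is annihilated by $\beta_j(E)$, defined as $a_j(E)$ for $E>0$ and as $a_j^*(E)$ for $E<0$. The charge and the energy in lead $j$ are
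\begin{equation*}
Q_j=\int\operatorname{sgn}(E)\,\beta_j^*(E)\beta_j(E)\,dE\;,\qquad
H_{0j}=\int|E|\,\beta_j^*(E)\beta_j(E)\,dE\;.
\end{equation*}
The operator $H_0=\sum_jH_{0j}\ge0$ implements $\tau^t$.

\item
The M\o ller morphisms are the norm limits $\gamma_\pm(A)=\lim_{t\to\pm\infty}\alpha^t(\tau^{-t}(A))$, $A\in\AAA_0$. The {\it many-body scattering operator} of the cycle is the unitary $\Sb_\eps$ on $\FF$ which acts trivially on the added modes and satisfies
\begin{equation}\label{defS}
\gamma_-^{-1}\gamma_+(A)=\Sb_\eps^*A\,\Sb_\eps\;.
\end{equation}
It is unique up to a phase. The state left in the leads by the cycle is $\Sb_\eps\Omega$.

\item
The {\it frozen elastic scattering matrix} is defined for $E\in B$ by the retarded Green's function of the interacting pump:
\begin{equation}\label{frozenS}
\begin{gathered}
S(s,E)=1-2\i\sin k\;G(s,E)\;,\\
G_{jj'}(s,E)=-\i\int_0^\infty\e^{\i Et}\,\omega_s\bigl(\{\alpha_s^t(d_j),d_{j'}^*\}\bigr)\,dt\;.
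\end{gathered}
\end{equation}
For $\lambda=0$ this is the usual scattering matrix. For $\lambda\neq0$ it omits the inelastic processes and has no reason to be unitary. We set $S(s)=S(s,0)$.

\item
The pump acts on energies of order $\eps$, which we magnify. Let $\Db_\eps$ be the unitary on $\FF$ which fixes $\Omega$ and implements $f(E)\mapsto\eps^{-1/2}f(E/\eps)$. In the magnified picture the variable conjugate to $E$ is the epoch of arrival at the pump:
\begin{equation*}
\check f(s)=(2\pi)^{-1/2}\int\e^{-\i Es}f(E)\,dE\;.
\end{equation*}
We denote by $S$ the operator which multiplies $\check f(s)$ by $S(s)$. If $S(s)$ is a smooth loop of unitaries, then $[S,\rho]$ is Hilbert-Schmidt, and by \cite{SS} there is a unitary $\Gamma(S)$ on $\FF$ with $\Gamma(S)a(f)\Gamma(S)^*=a(Sf)$. This is the basic representation of the loop group \cite{PS}.
\end{list}

\begin{thm}\label{main}
Assume A1--A3. There is $\lambda_0>0$ such that the following holds for $|\lambda|\le\lambda_0$. The objects just introduced exist, for $\eps$ small enough. The matrix $S(s)$ is unitary and smooth in $s$. There are real numbers $\vartheta_\eps$ such that
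\begin{equation}\label{mainlim}
\slim_{\eps\to0}\;\e^{\i\vartheta_\eps}\,\Db_\eps^*\,\Sb_\eps\,\Db_\eps=\Gamma(S)\;.
\end{equation}
\end{thm}

We keep these hypotheses from now on. Let $p_\eps$ be the joint distribution on $\Z^n$ of $Q_1,\dots,Q_n$ in the state $\Sb_\eps\Omega$. As all $Q_j$ vanish in the incoming state, this is the statistics of the pumped charge. If the pump at rest falls apart into $n$ pieces, one for each lead, it is the usual statistics of two charge measurements, one before and one after the cycle.

\begin{thm}\label{fcs}
As $\eps\to0$, $p_\eps$ converges in total variation and with all moments to the distribution $p$ given by
\begin{equation}\label{det}
\sum_{q\in\Z^n}p(q)\,\e^{\i\sum_j\theta_jq_j}
=\det\Bigl(1+(\e^{\i\theta}-1)(S\rho S^*-\rho)\,\e^{-\i\theta\rho}\Bigr)\;,
\end{equation}
where $\theta={\rm diag}(\theta_1,\dots,\theta_n)$. The mean and the variance of $Q_j$ converge to
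\begin{equation}\label{meanvar}
\frac{\i}{2\pi}\int(\dot SS^*)_{jj}\,ds\;,\qquad
\frac1{4\pi^2}\iint\frac{1-|(S(s)S(s')^*)_{jj}|^2}{(s-s')^2}\,ds\,ds'\;.
\end{equation}
The mean energy delivered to lead $j$ satisfies
\begin{equation}\label{diss}
\lim_{\eps\to0}\eps^{-1}(\Sb_\eps\Omega,H_{0j}\Sb_\eps\Omega)=\frac1{4\pi}\int(\dot S\dot S^*)_{jj}\,ds\;.
\end{equation}
\end{thm}

Eq.~(\ref{det}) is a regularized form of the Levitov-Lesovik determinant $\det(1+(S^*\e^{\i\theta}S\e^{-\i\theta}-1)\rho)$, cf.~\cite{ABGK}. The formula (\ref{bpt}) also holds pointwise in time. For an ammeter on the bond $(x,x+1)$ of lead $j$, $x\ge0$, let
\begin{equation*}
I_{j,x}=\i(a_{j,x+1}^*a_{j,x}-a_{j,x}^*a_{j,x+1})\;,\qquad
\langle I\rangle_j(s,x,\eps)=\omega_0\bigl(\alpha^{s/\eps}(I_{j,x})\bigr)\;.
\end{equation*}

\begin{thm}\label{cur}
There are $C^1$ functions $\mathcal Q_{j,x}(s)$, depending on $s$ only through $H(s)$, such that
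\begin{equation}\label{curlim}
\lim_{\eps\to0}\eps^{-1}\langle I\rangle_j(s,x,\eps)=\frac{\i}{2\pi}(\dot SS^*)_{jj}+\dot{\mathcal Q}_{j,x}(s)\;,
\qquad\lim_{x\to\infty}\dot{\mathcal Q}_{j,x}(s)=0\;.
\end{equation}
Both limits are uniform in $s$.
\end{thm}

\noindent{\bf Remark.}
$\mathcal Q_{j,x}$ is the charge held by the Friedel oscillations beyond the ammeter. It drops out of the charge per cycle. For Theorem~\ref{cur} the path need not be closed: by causality we may follow it up to a given epoch and then retrace it.\\

Before the proofs, here is the heuristic reason for (\ref{mainlim}). The outgoing field is a series in the incoming fields, with terms of degree $1,3,5,\dots$ after normal ordering. Each field with energy of order $\eps$ carries a factor $\eps^{1/2}$. The term of degree $p$ is thus smaller than the linear one by $\eps^{(p-1)/2}$, and only the linear term survives. Since incoming and outgoing fields obey the same anticommutation relations, its coefficient must be unitary. This is the phase space argument of Fermi liquid theory \cite{La,No}. Two things are needed to make it a proof. The series must be controlled over times of order $\eps^{-1}$, during which the Hamiltonian changes by an amount of order one. And one must rule out that charge is carried off by excitations with energies much larger, or much smaller, than $\eps$, which the rescaled fields do not see.\\

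Some comments on the scope of the results are in order.

1) The coupling $\lambda$ is fixed as $\eps\to0$, and $S$ includes the interaction to all orders. The threshold $\lambda_0$ depends only on $m$, on $\sup_s\|W(s)\|$ and on the dwell time (\ref{dwell}) of the non-interacting pump. The amplitude of the cycle need not be small.

2) Theorem~\ref{main} is an adiabatic theorem for a gapless interacting system, and one in which the ground state is not followed. The probability of being back in it after the cycle tends to $|(\Omega,\Gamma(S)\Omega)|^2$. By (\ref{diss}) this is less than one unless $S(s)$ is constant. The theorem also covers excited incoming states $\Db_\eps\Psi$, such as those prepared by slow voltage pulses \cite{ILL}.

3) Some restriction on the interaction is expected to be necessary. At the two-channel Kondo point the elastic amplitude at the Fermi energy is believed to vanish \cite{ML}, and (\ref{bpt}) then has to be replaced \cite{SO}. We use the smallness of $\lambda$ only in Prop.~\ref{kernels}.

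4) We do not treat strong interactions, bound states or positive temperature, and we do not compute $\vartheta_\eps$. For independent electrons, \cite{AEGSS} allows for bound states and for general occupation functions, so that result is not contained in ours.\\

In the physics literature, pumping through interacting dots has been analyzed in \cite{Ao,SGKF,SO,FS}, among others. In particular, \cite{FS} traces the corrections to (\ref{bpt}) to inelastic scattering, which in the model studied there dies out at zero temperature. These works use effective non-interacting models, or gradient and linear response expansions whose validity is assumed. The formulas in Theorem~\ref{fcs} were found for independent electrons, see \cite{LL,LLL,ILL,AK,AEGS1,AEGS2}.

On the mathematical side, \cite{ABGK} establishes the determinant formula for independent fermions, given the one-particle evolution. We know of no earlier proof that the statistics of a pump with finite dwell time converges to that of its frozen scattering matrix, even for $\lambda=0$. M\o ller morphisms for weak local interactions are constructed in \cite{BM,FMU,JOP,CMP}. The last of these papers works under a hypothesis like A3 and shows that the steady state does not depend on how couplings are switched on. It does not address transport during the switching. We construct the morphisms anew, because we need estimates that are uniform in $\eps$. Solving a quantum Langevin equation to this end is an idea that goes back to \cite{Ma}. Many-body adiabatic theorems are available in the presence of a gap \cite{BDF}, or for weak driving \cite{GLMP}.\\

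In Sect.~\ref{s2} we solve the equations of motion in the pump. In Sect.~\ref{s3} we check that the scattering data are well defined. Theorems~\ref{main}, \ref{fcs} and \ref{cur} are proved in Sects.~\ref{s4}, \ref{s5} and \ref{s6}. Computations in the limiting state are collected in the Appendix.\\

As to notation, functions of the epoch are expanded as $\varphi(s)=\int\hat\varphi(\nu)\e^{-\i\nu s}d\nu$. We write $\omega_F=(\Omega,\cdot\,\Omega)$ and $u\cdot v=\sum_ju_jv_j$. The operator $\beta(f)$, for $f$ supported in $E>0$ or in $E<0$, is $a(f)$ or $a^*(f)$ respectively. Constants $C$ are independent of $\eps$.

\section{The fields in the pump}\label{s2}

Once the leads are eliminated, the operators $c(t)=(c_l(t))_{l=1}^m$ obey a nonlinear Langevin equation driven by the incoming field. We solve it by a series in that field. The lead propagators decay only like $|t|^{-3/2}$, which is too slow for a termwise expansion in $\eps$. We shall instead regard the coefficients of the series as functions of the epoch, and show that they converge to the frozen ones together with their derivatives.

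Set
\begin{equation*}
K_x(t)=\int\phi_x(E)g(E)\e^{-\i Et}dE\;,\qquad
\varphi_f(t)=\int\overline{f(E)}g(E)\e^{\i Et}dE\in\C^n\;.
\end{equation*}
The Fourier transforms of $\phi_xg$ and of $g$ are given by Bessel functions and decay like $|t|^{-3/2}$ and $|t|^{-5/4}$. Hence $K_x$ is integrable, and so is $\varphi_f$ if $f$ is a Schwartz function. Moreover, for $\Im z\ge0$ and $x\ge1$,
\begin{equation}\label{lap}
\i\int_0^\infty\e^{\i zu}K_x(u)\,du=\zeta(z)^x\;,
\end{equation}
because $-\zeta^x$ is the matrix element of $(z-h_0)^{-1}$ between the sites $x$ and $1$. The Heisenberg equations give $\frac d{dt}\alpha^t(\tau^{-t}(a(f)))=\i\varphi_f(t)\cdot d(t)$. By integration and density the morphisms $\gamma_\pm$ exist. They are isometric, and
\begin{align}
\gamma_+(a(f))&=\gamma_-(a(f))+\i\int_{-\infty}^\infty\varphi_f(t)\cdot d(t)\,dt\;,\qquad(\varphi_f\in L^1)\;,\label{inout}\\
a_{j,x}(t)&=\gamma_-(\tau^t(a_{j,x}))+\i\int_0^\infty K_x(u)d_j(t-u)\,du\;,\qquad(x\ge1)\;.\label{lead}
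\end{align}
Let $\xi_j(t)=\tau^t(a_{j,1})$. Write $[c_l,W(s)]=F_l(s;c)$, a polynomial in $c$ and $c^*$ in which every monomial has one more $c$ than $c^*$. Inserting (\ref{lead}) in the equation of motion for $c$ we obtain
\begin{equation}\label{lang}
\i\dot c(t)-h(\eps t)c(t)+\i P\int_0^\infty K_1(u)c(t-u)\,du=y(t)\;,
\end{equation}
with $y(t)=-\iota\gamma_-(\xi(t))+\lambda F(\eps t;c(t))$. All of this also applies to the frozen dynamics, whose M\o ller morphisms we call $\gamma_{s,\pm}$.

Fix an integer $N\ge3$ and $\eta>0$. Let $X$ consist of the functions $f(s)=f_\infty+\tilde f(s)$, where $f_\infty$ is constant and $\tilde f,\dots,\tilde f^{(N)}$ are continuous, integrable and vanish at infinity. With the norm
\begin{equation*}
\|f\|_X=\sum_{p=0}^N\frac{\eta^p}{p!}\bigl(\|f^{(p)}\|_\infty+\eta\|\tilde f^{(p)}\|_1\bigr)
\end{equation*}
it is a Banach algebra, by the Leibniz rule. Translations are isometric and strongly continuous on $X$, and $\|f\|_X\downarrow\|f\|_\infty$ as $\eta\downarrow0$. If $f$ has no zero on $\R\cup\{\infty\}$, then $1/f\in X$. The characters of $X$ are therefore the evaluations at the points of $\R\cup\{\infty\}$. By A1 and A2 the coefficients of $h$ and $F$ belong to $X$.

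Let $\mathcal W$ be the space of $m\times m$ matrices $Z(u;s)$ with entries in $L^1(\R_+,X)$, normed by the sum of the norms of the entries. We first invert the linear part of (\ref{lang}).

\begin{lem}\label{prop}
For small $\eps\ge0$ there is $R^\eps\in\mathcal W$, with $R^\eps\to R^0$ as $\eps\to0$, such that bounded continuous solutions of (\ref{lang}), with any bounded continuous $y$, satisfy
\begin{equation}\label{inv}
c(t)=\int_0^\infty R^\eps(u;\eps t)\,y(t-u)\,du\;.
\end{equation}
For the equation frozen at $s$ the same holds with $R^0(u;s)$, whose Laplace transform is $(z-h(s)+\zeta(z)P)^{-1}$.
\end{lem}

\begin{proof}[{\bf Proof.}]
Let $Z\in\mathcal W$ act on bounded functions as $R^\eps$ does in (\ref{inv}). Composition corresponds to the product
\begin{equation*}
(Z*_\eps Z')(u;s)=\int_0^uZ(v;s)Z'(u-v;s-\eps v)\,dv\;.
\end{equation*}
For each $\eps\geq 0$ this makes $\mathcal W$ a Banach algebra, to which we adjoin a unit. By dominated convergence, $Z*_\eps Z'\to Z*_0Z'$ as $\eps\to0$.

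On bounded functions, $\i\partial_t+\i$ is inverted by convolution with $r_0(u)=-\i\e^{-u}$, $u>0$. So (\ref{lang}) becomes $(1-Z^\eps)c=r_0*y$, where
\begin{equation*}
Z^\eps(u;s)=r_0(u)\bigl(h(s-\eps u)+\i\bigr)-\i P\int_0^ur_0(u-v)K_1(v)\,dv\;,
\end{equation*}
and $Z^\eps\to Z^0$ in $\mathcal W$. By (\ref{lap}) the Laplace transform of $1-Z^0$ is
\begin{equation*}
(z+\i)^{-1}\bigl(z-h(s)+\zeta(z)P\bigr)\;.
\end{equation*}
This matrix is invertible for real $z$ by A3, and for $\Im z>0$ because then $\Im\zeta>0$. It tends to $1$ as $z\to\infty$.

The entries of $1-Z^0$ lie in the commutative Banach algebra $\C\oplus L^1(\R_+,X)$ with product $*_0$. Its characters are the projection onto $\C$ and the Laplace transforms at $\Im z\ge0$, evaluated at $s\in\R\cup\{\infty\}$. None of them annihilates $\det(1-Z^0)$. By Gelfand's theorem and Cramer's rule, $1-Z^0$ has a $*_0$-inverse $1+Y^0$ with $Y^0\in\mathcal W$.

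Both $*_\eps$-products of $1-Z^\eps$ and $1+Y^0$ now tend to $1$. For small $\eps$ the Neumann series thus provides a $*_\eps$-inverse $1+Y^\eps$ of $1-Z^\eps$, with $Y^\eps\to Y^0$. We set $R^\eps=(1+Y^\eps)*_\eps r_0$.
\end{proof}

Since $R^0$ does not depend on $N$ or $\eta$, neither does the finite number
\begin{equation}\label{dwell}
\mathcal T=\sum_{l,l'}\int_0^\infty\sup_s|R^0_{ll'}(u;s)|\,du\;.
\end{equation}

We next set up the series. A {\it word} $w$ of length $|w|=p$ is a sequence of $p$ letters, each consisting of a time $u_i\in\R$, a lead $j_i$, and a choice of $\xi$ or $\xi^*$. It labels the monomial
\begin{equation*}
M_w=\xi^\#_{j_1}(-u_1)\cdots\xi^\#_{j_p}(-u_p)\;,\qquad\|M_w\|\le1\;.
\end{equation*}
We say that $w$ has {\it charge one} if $M_w$ contains one more $\xi$ than $\xi^*$. We write $\int dw$ for the integral over the times and the sum over all discrete data, including $p\ge1$. A {\it kernel} is an $X$-valued function $b(w;s)$ with
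\begin{equation*}
\|b\|=\int dw\,2^{|w|}\|b(w;\cdot)\|_X<\infty\;.
\end{equation*}
It defines the operators $\pi_s(b)=\int dw\,b(w;s)M_w\in\AAA_0$.

\begin{prop}\label{kernels}
There is $\lambda_0>0$, depending only on $m$, $\mathcal T$ and $\sup_s\|W(s)\|$, with the following property. For $|\lambda|\le\lambda_0$, any $N$, suitable $\eta$ and small $\eps\ge0$ there are kernels $b^\eps=(b^\eps_l)_{l=1}^m$, supported on words of charge one, such that $\|b_l^\eps-b_l^0\|\to0$ as $\eps\to0$, and
\begin{equation}\label{series}
c(t)=\gamma_-\bigl(\tau^t\pi_{\eps t}(b^\eps)\bigr)\quad(\eps>0)\;,\qquad
\alpha_s^t(c)=\gamma_{s,-}\bigl(\tau^t\pi_s(b^0)\bigr)\;.
\end{equation}
\end{prop}

\begin{proof}[{\bf Proof.}]
The kernels form a Banach $*$-algebra under
\begin{equation*}
(bb')(w)=\sum_{w=w'w''}b(w')b'(w'')\;,\qquad b^*(w)=\overline{b(w^*)}\;,
\end{equation*}
where $w^*$ is the reversed word with $\xi$ and $\xi^*$ exchanged. Each $\pi_s$ is a contractive $*$-homomorphism. Let $w-v$ be the word with all times lowered by $v$, and set $(\Theta^\eps_vb)(w;s)=b(w-v;s-\eps v)$. These maps are isometric and strongly continuous in $(\eps,v)$, and
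\begin{equation}\label{shift}
\tau^t\pi_{\eps t}(\Theta_v^\eps b)=\tau^{t-v}\pi_{\eps(t-v)}(b)\;.
\end{equation}
Consider the equation
\begin{equation}\label{fix}
b=b^\eps_{\rm lin}+\lambda\int_0^\infty R^\eps(v)\,\Theta_v^\eps F(b)\,dv\;.
\end{equation}
Here $b^\eps_{{\rm lin},l}$ equals $-R^\eps_{lj}(u)$ on the one-letter words $\xi_j(-u)$, $u>0$, and vanishes otherwise. The right side preserves the closed subspace of kernels supported on words of charge one.

Choose $\eta$ so small that $\|R^0\|<\mathcal T+1$, and that the $X$-norms of the coefficients of $F$ exceed their suprema by at most $1$. For small $\eps$ we then have $\|R^\eps\|\le\mathcal T+1$ and $\|b^\eps_{{\rm lin},l}\|\le2\mathcal T+2$. On the ball $\max_l\|b_l\|\le2\mathcal T+3$ the polynomial $F$ is bounded by a constant $L$, and Lipschitz with that constant. We may take $L$ to depend only on $m$, $\mathcal T$ and $\sup_s\|W(s)\|$, and to serve equally for the corresponding ball in $\AAA^m$.

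Set $\lambda_0^{-1}=2L(\mathcal T+1)$. The right side of (\ref{fix}) then maps the ball to itself and is a contraction with constant $1/2$. For fixed $b$ it is continuous at $\eps=0$. Hence so is the fixed point $b^\eps$.

By (\ref{shift}), the function $\gamma_-(\tau^t\pi_{\eps t}(b^\eps))$ solves (\ref{inv}) with $y$ as below (\ref{lang}). So does $c(t)$, by Lemma~\ref{prop}. Both stay in the ball in $\AAA^m$. The supremum over $t$ of their distance is therefore at most half of itself, and vanishes. Evaluating (\ref{fix}) for $\eps=0$ at a fixed $s$, we get the frozen statement in the same way.
\end{proof}

We write $\dk^\eps=\iota^*b^\eps$ for the kernels of the contact operators, and split them as $\dk^\eps=\dk^\eps_\infty+\tilde\dk^\eps$ according to the definition of $X$.

\section{The scattering operator and the scattering matrix}\label{s3}

We now verify that the objects in Theorem~\ref{main} exist. The following elementary bound will be used throughout. It says that the time average of an odd monomial is controlled by the $L^2$ norm of the weight, just as for a single fermion field.

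\begin{lem}\label{odd}
For words of odd length,
\begin{align}
\int dt\,\|\{\tau^t(M_w),M_{w'}\}\|&\le|w||w'|\,\|K_1\|_1\;,\label{anti}\\
\Bigl\|\int dt\,\varphi(t)\tau^t(M_w)\Bigr\|&\le|w|\,\|K_1\|_1^{1/2}\|\varphi\|_2\;.\label{smooth}
\end{align}
\end{lem}

\begin{proof}[{\bf Proof.}]
We have $\{\xi_j(t),\xi_{j'}^*(t')\}=\delta_{jj'}K_1(t-t')$. Move the letters of one monomial past those of the other, one transposition at a time. This shows, for words of any length:
\begin{equation}\label{graded}
\parbox{0.8\textwidth}{the graded commutator of $\tau^t(M_w)$ and $M_{w'}$ is a sum of $|w||w'|$ monomials of length $|w|+|w'|-2$, each with a coefficient bounded by a translate of $|K_1(t)|$.}
\end{equation}
This gives (\ref{anti}). For the operator $A$ in (\ref{smooth}) we use $A^*A\le\{A^*,A\}$, followed by (\ref{anti}) and Young's inequality.
\end{proof}

For a word of charge one let $w\setminus i$ be the word without its $i$-th letter, and set
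\begin{equation}\label{kappa}
\kappa_j(w,E)=\sum_i(-1)^{i-1}\,\omega_F(M_{w\setminus i})\,\e^{\i Eu_i}\;,
\end{equation}
where the sum runs over the letters of the form $\xi_j(-u_i)$. Clearly $|\kappa_j|\le|w|$, and
\begin{equation}\label{kappa2}
\omega_F(\{M_w,a^*(f)\})=\int g(E)\,\kappa(w,E)\cdot f(E)\,dE\;.
\end{equation}

\begin{prop}\label{exist}
Let $|\lambda|\le\lambda_0$ and let $\eps$ be small.
\begin{enumerate}
\item[(a)] $\gamma_\pm$ and $\gamma_{s,\pm}$ are isomorphisms onto $\AAA$. The ground state $\omega_s$ is unique, and $\omega_s\circ\gamma_{s,\pm}=\omega_F$. The unitary $\Sb_\eps$ exists.
\item[(b)] The integral in (\ref{frozenS}) converges absolutely, and for $E\in B$
\begin{equation}\label{Gker}
G_{jj'}(s,E)=-\int dw\,\dk^0_j(w;s)\,\kappa_{j'}(w,E)\;.
\end{equation}
In particular $s\mapsto G(s,\cdot)\in C(B)$ is smooth.
\item[(c)] The frozen scattering automorphism $\sigma_s=\gamma_{s,-}^{-1}\gamma_{s,+}$ preserves $\omega_F$, and for $f,f'\in L^2(B,\C^n)$
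\begin{equation}\label{elastic}
\omega_F\bigl(\{\sigma_s(a(f')),a^*(f)\}\bigr)=\int\overline{f'(E)}\cdot S(s,E)f(E)\,dE\;.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}[{\bf Proof.}]
(a) The range of $\gamma_-$ is a $C^*$-subalgebra. It contains every $c_l(t)$ by (\ref{series}), and then every $a_{j,x}$ by (\ref{lead}). So it is all of $\AAA$. The antilinear automorphism fixing the $c_l$ and $a_{j,x}$ turns $\gamma_+$ into the morphism $\gamma_-$ for the complex conjugate of $H(-s)$. That family satisfies the same hypotheses, with $[-1,0]$ in place of $[0,1]$, and has the same $\mathcal T$, since $h$ and $R^0$ are merely transposed. Hence $\gamma_+$ is onto as well. The same applies to $\gamma_{s,\pm}$.

A ground state of $\tau$ vanishes on $A^*A$ whenever $A$ lowers the energy. It thus vanishes on all $\beta(f)^*\beta(f)$ and equals $\omega_F$. Since $\alpha_s^t\gamma_{s,\pm}=\gamma_{s,\pm}\tau^t$, the claims about $\omega_s$ follow. In particular $\sigma_s$ preserves $\omega_F$, and is implemented by an even unitary which fixes $\Omega$.

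By A2 we have $\gamma_-=\gamma_{0,-}$. Also $\alpha^t(A)=V^*\alpha_0^t(A)V$ for $t\ge1/\eps$, where $V\in\AAA$ is the even unitary given by the Dyson series of $H(\eps t)-H(0)$. So $\gamma_-^{-1}\gamma_+$ differs from $\sigma_0$ by an even inner automorphism, and $\Sb_\eps$ exists.

(b) Absolute convergence follows from (\ref{series}) and (\ref{anti}). For the frozen dynamics and Schwartz $f$,
\begin{equation*}
\gamma_{s,-}(a^*(f))=a^*(f)+\i\int_{-\infty}^0\overline{\varphi_f(t)}\cdot\alpha_s^t(d^*)\,dt\;.
\end{equation*}
Since $d_j$ anticommutes with $a^*(f)$, and $\omega_s$ is stationary,
\begin{equation}\label{Gf}
\omega_F\bigl(\{\pi_s(\dk_j^0),a^*(f)\}\bigr)=\omega_s\bigl(\{d_j,\gamma_{s,-}(a^*(f))\}\bigr)
=-\int g(E)\,(G(s,E)f(E))_j\,dE\;.
\end{equation}
Comparison with (\ref{kappa2}) yields (\ref{Gker}). Smoothness follows because $N$ is arbitrary.

(c) Insert the frozen version of (\ref{inout}) and use (\ref{Gf}), together with $2\pi g^2=2\sin k$.
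\end{proof}

From now on we identify $\AAA$ with $\AAA_0$ by means of $\gamma_-$. The initial state is then $\Omega$, and $d(t)=\tau^t\pi_{\eps t}(\dk^\eps)$.

\section{The adiabatic limit}\label{s4}

Let $\Ub_\eps=\Db_\eps^*\Sb_\eps\Db_\eps$ and $\Psi_\eps=\Ub_\eps\Omega$. The proof of Theorem~\ref{main} has two parts. The first identifies the outgoing fields on the energy scale $\eps$.

\begin{prop}\label{fields}
For every $f\in L^2(\R,\C^n)$,
\begin{equation*}
\slim_{\eps\to0}\Ub_\eps^*a^\#(f)\Ub_\eps=a^\#(S^*f)\;.
\end{equation*}
The matrices $S(s)$ are unitary.
\end{prop}

The second shows that nothing is produced on other scales.

\begin{prop}\label{tight}
We have $\beta_j(E)\Psi_\eps=\Ub_\eps y_j^\eps(E)$, where the vectors $y_j^\eps(E)$ converge as $\eps\to0$ for every $E\ne0$. For every $N$ and small enough $\eps$,
\begin{equation}\label{decay}
\|y_j^\eps(E)\|\le C_N(1+|E|)^{-N+1/2}\;.
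\end{equation}
\end{prop}

Both rest on a formula for the outgoing field. For a word of odd length define
\begin{equation*}
\Phi_\eps(w,\varphi)=\eps^{1/2}\int dt\,\varphi(\eps t)\,\Db_\eps^*\tau^t(M_w)\Db_\eps
=\eps^{-1/2}\int ds\,\varphi(s)\,\e^{\i sH_0}\Db_\eps^*M_w\Db_\eps\e^{-\i sH_0}\;.
\end{equation*}
By (\ref{smooth}) this extends to all $\varphi\in L^2$, with
\begin{equation}\label{unif}
\|\Phi_\eps(w,\varphi)\|\le C|w|\,\|\varphi\|_2\;.
\end{equation}
Let $\mathcal L$ be the space of functions $b(w;s)$ on words of charge one with $\int dw\,|w|\|b(w;\cdot)\|_2<\infty$. Then $\Phi_\eps(b)=\int dw\,\Phi_\eps(w,b(w;\cdot))$ is bounded on $\mathcal L$, uniformly in $\eps$. With $f_\eps(E)=g(\eps E)f(E)$, Eqs.~(\ref{defS}, \ref{inout}, \ref{series}) give
\begin{equation}\label{out}
\Ub_\eps^*a(f)\Ub_\eps=a(f)+\i\sqrt{2\pi}\;\Phi_\eps\bigl(\overline{\check f_\eps}\cdot\dk^\eps\bigr)\;,
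\end{equation}
first for Schwartz $f$, and by continuity for all $f$. We also introduce the field $\psi_j(s)=(2\pi)^{-1/2}\int\e^{-\i Es}a_j(E)dE$, so that $a(f)=\int\overline{\check f(s)}\cdot\psi(s)\,ds$.

\begin{lem}\label{linear}
If $b^\eps\to b$ in $\mathcal L$, then
\begin{equation*}
\slim_{\eps\to0}\Phi_\eps(b^\eps)=\sqrt{2\pi}\,g(0)\int dw\int ds\,b(w;s)\,\kappa(w,0)\cdot\psi(s)\;,
\end{equation*}
and the adjoints converge strongly too.
\end{lem}

\begin{proof}[{\bf Proof.}]
By (\ref{unif}) and dominated convergence it suffices to treat a single $\Phi_\eps(w,\varphi)$. By density we may assume that $\hat\varphi$ is smooth and supported in $[-r,r]$, and apply the operator to a vector of energy at most $r$. Note that
\begin{equation}\label{scaled}
\Db_\eps^*\xi_j(-u)\Db_\eps=\eps^{1/2}\int g(\eps E)\e^{\i\eps Eu}a_j(E)\,dE\;.
\end{equation}
By Wick's theorem, $M_w$ is a finite sum of monomials of odd degree, normal ordered with respect to $\Omega$, with coefficients independent of $\eps$.

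The part of degree one is $\sum_i(-1)^{i-1}\omega_F(M_{w\setminus i})\,\xi_{j_i}(-u_i)$. Creation operators do not occur in it, because $\omega_F$ is gauge invariant and $w$ has charge one. By (\ref{scaled}) the letter $\xi_j(-u)$ contributes
\begin{equation*}
2\pi\int g(\eps E)\e^{\i\eps Eu}\hat\varphi(-E)\,a_j(E)\,dE\;\longrightarrow\;
\sqrt{2\pi}\,g(0)\int\varphi(s)\psi_j(s)\,ds\;,
\end{equation*}
with convergence in norm. These terms add up to the stated limit.

Now take a normal ordered monomial of degree $p\ge3$. Its contribution changes the energy by at most $r$. We may therefore place the monomial between two spectral projections of $H_0$ onto $[0,2r]$. Write it as a sum of products with all $\beta^*$ to the left of all $\beta$. A factor $\beta_j(E)$ with $|E|>2r$ can be anticommuted to the right, where it annihilates the projection, and similarly for $\beta_j^*(E)$ on the left. So every integral (\ref{scaled}) may be restricted to $|E|\le2r$, after which it has norm at most $\|g\|_\infty(4r\eps)^{1/2}$. The contribution is thus bounded by $C\|\varphi\|_1\eps^{(p-1)/2}$. The same argument applies to the adjoint.
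\end{proof}

\begin{proof}[{\bf Proof} {\rm of Prop.~\ref{fields}.}]
The argument of $\Phi_\eps$ in (\ref{out}) converges in $\mathcal L$ to $g(0)\overline{\check f}\cdot\dk^0$. By Lemma~\ref{linear} and (\ref{Gker}), the right side of (\ref{out}) converges to
\begin{equation*}
\int\overline{\check f(s)}\cdot\bigl(1-2\pi\i g(0)^2G(s,0)\bigr)\psi(s)\,ds=a(S^*f)\;,
\end{equation*}
and likewise for the adjoint. Products of bounded, strongly convergent families converge strongly. The anticommutation relations therefore pass to the limit, and $\|S^*f\|=\|f\|$ for all $f$. Since $S(s)$ is a continuous square matrix, it is unitary for all $s$.
\end{proof}

\begin{proof}[{\bf Proof} {\rm of Prop.~\ref{tight}.}]
We have
\begin{equation}\label{pos}
\Phi_\eps(w,\varphi)\Omega=2\pi\eps^{-1/2}\hat\varphi(H_0)\Db_\eps^*M_w\Omega\;.
\end{equation}
As $H_0\ge0$, only the restriction of $\hat\varphi$ to $[0,\infty)$ matters. So (\ref{unif}) improves to
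\begin{equation}\label{half}
\|\Phi_\eps(w,\varphi)\Omega\|\le C|w|\,\|\hat\varphi\|_{L^2(0,\infty)}\;.
\end{equation}
Apply (\ref{out}) to $\Omega$, with $f$ smooth and compactly supported in $E>0$. The first term vanishes. So does the contribution of the constant part $\dk^\eps_\infty$, because $\sqrt{2\pi}\,\overline{\check f_\eps(s)}=\int\overline{f_\eps(E)}\e^{\i Es}dE$ has no frequencies $\nu\ge0$. What remains is $\int\overline{f(E)}\cdot y^\eps(E)\,dE$, with
\begin{equation*}
y_j^\eps(E)=\i g(\eps E)\,\Phi_\eps\bigl(\e^{\i Es}\tilde\dk^\eps_j\bigr)\Omega\;,\qquad(E>0)\;.
\end{equation*}
These vectors converge by Lemma~\ref{linear}. The Fourier transform of $\tilde\dk^\eps_j(w;\cdot)$ is bounded by $C(1+|\nu|)^{-N}\|\dk^\eps_j(w;\cdot)\|_X$, and only $\nu\ge E$ enters (\ref{half}). This proves (\ref{decay}). For $E<0$ we argue in the same way with the adjoint of (\ref{out}), and find $y_j^\eps(E)=-\i g(\eps E)\Phi_\eps(\e^{\i Es}\tilde\dk_j^\eps)^*\Omega$.
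\end{proof}

\begin{proof}[{\bf Proof} {\rm of Theorem~\ref{main}.}]
Only (\ref{mainlim}) is left. The operator $\Gamma(S)$ exists by Lemma~\ref{app}. Set $\Psi=\Gamma(S)\Omega$. Choose an orthonormal basis $f_1,f_2,\dots$ of functions, each supported in $E>0$ or in $E<0$. Let $\Pi^{(M)}$ project onto the states in which all modes $i>M$ are unexcited. This projection has finite rank, and
\begin{equation*}
\|(1-\Pi^{(M)})\Psi_\eps\|^2\le\sum_{i>M}\|\beta(f_i)\Psi_\eps\|^2\;.
\end{equation*}
By Prop.~\ref{tight} the right side is the tail of the squared norm of $y^\eps$, expanded in this basis, and $y^\eps$ converges in $L^2$. Its limit as $\eps\to0$ is therefore small for large $M$. Hence every sequence $\Psi_\eps$ with $\eps\to0$ has a norm convergent subsequence.

Let $\Psi'$ be a limit point. If $f$ is supported in $E>0$, then by Prop.~\ref{fields}
\begin{equation*}
\|a(Sf)\Psi'\|=\lim\|\Ub_\eps^*a(Sf)\Ub_\eps\Omega\|=\|a(f)\Omega\|=0\;.
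\end{equation*}
Similarly $a^*(Sf)\Psi'=0$ if $f$ is supported in $E<0$. So $\Gamma(S)^*\Psi'$ is a multiple of $\Omega$. It follows that $|(\Psi,\Psi_\eps)|\to1$. We choose the phase of $\Sb_\eps$ so that $\Psi_\eps\to\Psi$.

Let $A$ be a polynomial in the fields and $A'=\Gamma(S)^*A\Gamma(S)$. Then
\begin{equation*}
\|\Ub_\eps A'\Omega-A\Psi_\eps\|=\|(A'-\Ub_\eps^*A\Ub_\eps)\Omega\|\to0\;,
\end{equation*}
while $A\Psi_\eps\to A\Psi=\Gamma(S)A'\Omega$. The vectors $A'\Omega$ are dense.
\end{proof}

We keep this choice of phase and record a consequence. Now that $\Ub_\eps$ converges strongly, Prop.~\ref{tight} shows that $\beta_j(E)\Psi_\eps$ converges pointwise, under the bound (\ref{decay}). Therefore
\begin{equation}\label{star}
\|\Psi_\eps-\Psi\|_*\to0\;,\quad\mbox{where}\quad
\|\Upsilon\|_*^2=\|\Upsilon\|^2+\sum_j\int(1+|E|)^3\|\beta_j(E)\Upsilon\|^2dE\;.
\end{equation}

\section{The counting statistics}\label{s5}

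Convergence of the state gives convergence of the distribution of the charges. For the noise and the higher moments we also need to know that large numbers of excitations are improbable. Let $\NN_\Lambda=\sum_j\int_\Lambda\beta_j^*(E)\beta_j(E)dE$ and $\NN=\NN_\R$. We write $\langle\cdot\rangle$ for expectations in $\Psi_\eps$.

\begin{lem}\label{mom}
For every $p$, $\limsup_{\eps\to0}\langle\NN^p\rangle<\infty$.
\end{lem}

\begin{proof}[{\bf Proof.}]
We first show that, for smooth $f_i$ compactly supported in $E>0$ or in $E<0$,
\begin{equation}\label{multi}
\|\beta(f_1)\cdots\beta(f_q)\Psi_\eps\|\le C_q\prod_i\|f_i\|_1\;.
\end{equation}
Use (\ref{out}) or its adjoint to write $\Ub_\eps^*\beta(f)\Ub_\eps=Y_\infty(f)+\tilde Y(f)$, where $\tilde Y(f)$ is the contribution of $\tilde\dk^\eps$. We saw in the proof of Prop.~\ref{tight} that $Y_\infty(f)\Omega=0$. Expand the product in (\ref{multi}) and move each $Y_\infty$ to the right until it meets $\Omega$, starting with the rightmost one. The result is a finite sum of products of factors $\tilde Y$ and of nested graded commutators
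\begin{equation}\label{nested}
[Y_\infty(f_{i_1}),[\dots,[Y_\infty(f_{i_{l-1}}),\tilde Y(f_{i_l})]\dots]]\;,\qquad(l\ge2)\;.
\end{equation}
Since $\|\check f_\eps\|_\infty\le C\|f\|_1$, we have $\|\tilde Y(f)\|\le C\|f\|_1$ by (\ref{unif}).

To bound (\ref{nested}), consider operators $Z=\int\mathsf m(dw)\,\Db_\eps^*M_w\Db_\eps$, where $\mathsf m$ is a measure on words of one parity, the empty word included. For $r\ge1$ let $\|Z\|_{(r)}$ be the infimum of $\int|\mathsf m|(dw)\,r^{|w|}$ over such representations, so that $\|Z\|\le\|Z\|_{(r)}$. The kernel $\tilde\dk^\eps$ is integrable in $s$, which gives
\begin{equation*}
\|\tilde Y(f)\|_{(2)}\le C\eps^{-1/2}\|f\|_1\;.
\end{equation*}
For $1\le r'<r\le2$ we claim that
\begin{equation*}
\|[Y_\infty(f),Z]\|_{(r')}\le C_{r,r'}\,\eps^{1/2}\|f\|_1\|Z\|_{(r)}\;.
\end{equation*}
Indeed, $Y_\infty(f)$ has two parts. The part $\beta(f)$ removes one letter from $M_w$, with a coefficient at most $\eps^{1/2}\|g\|_\infty\|f\|_1$ by (\ref{scaled}). The other part is an integral of monomials $\Db_\eps^*\tau^t(M_{w'})\Db_\eps$ with weight at most $C\eps^{1/2}\|f\|_1|\dk^\eps_\infty(w')|$, or the adjoint of one, and (\ref{graded}) makes the integral over $t$ converge. The factors $|w|$ and $|w'|$ are absorbed because $r'<r\le2$. Thus (\ref{nested}) is bounded by $C\eps^{(l-2)/2}$ times the product of the $L^1$ norms, and (\ref{multi}) follows.

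Now let the $f_i$ in (\ref{multi}) approach delta functions. This shows that $\|\beta_{j_1}(E_1)\cdots\beta_{j_q}(E_q)\Psi_\eps\|\le C_q$ almost everywhere. (After a cutoff on $\NN$ the function is in $L^2$, and Lebesgue's differentiation theorem applies.) The $q$-th factorial moment of $\NN_\Lambda$ is therefore at most $C_q^2(n|\Lambda|)^q$. This takes care of $\Lambda=(-1,1)$. For $\Lambda=\{L\le|E|<2L\}$ with $L\ge1$ we combine it with (\ref{decay}):
\begin{equation*}
\langle\NN_\Lambda^p\rangle\le\langle\NN_\Lambda\rangle^{1/2}\langle\NN_\Lambda^{2p-1}\rangle^{1/2}\le CL^{1-N}L^{p-1/2}\;.
\end{equation*}
We take $N\ge p+1$ and sum over $L=1,2,4,\dots$ by Minkowski's inequality.
\end{proof}

\begin{proof}[{\bf Proof} {\rm of Theorem~\ref{fcs}.}]
The $Q_j$ commute with $\Db_\eps$, so $p_\eps$ is their distribution in $\Psi_\eps$. Since $\Psi_\eps\to\Psi$ in norm, $p_\eps$ converges in total variation to their distribution $p$ in $\Psi$. As $|Q_j|\le\NN$, Lemma~\ref{mom} gives the convergence of all moments. We have $\Db_\eps^*H_{0j}\Db_\eps=\eps H_{0j}$, so by (\ref{star}) the left side of (\ref{diss}) is the expectation of $H_{0j}$ in $\Psi$. The values of these quantities in $\Psi$ are computed in Lemma~\ref{app2}.
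\end{proof}

\section{The current}\label{s6}

The current at a fixed site is of order $\eps$, whereas we control the kernels only up to errors $o(1)$. The way around this is an exact identity. It writes the current as the outgoing minus the incoming flux, plus a remainder with an explicit factor $\eps$. The fluxes are known from Sect.~\ref{s4}, and the remainder becomes a total derivative. We fix $j$ and omit it where possible.

For a bounded interval $\Lambda$ let $\psi^\Lambda(s)=(2\pi)^{-1/2}\int_\Lambda\e^{-\i Es}a_j(E)dE$, a bounded operator, and define the quadratic form
\begin{equation*}
J^\Lambda_s(\Upsilon)=\|\psi^\Lambda(s)\Upsilon\|^2-\|\psi^\Lambda(s)\Omega\|^2\|\Upsilon\|^2\;.
\end{equation*}

\begin{lem}\label{flux}
Uniformly in $s$,
\begin{equation*}
\lim_{\eps\to0}J_s^{B/\eps}(\Psi_\eps)=\frac{\i}{2\pi}(\dot SS^*)_{jj}\;.
\end{equation*}
\end{lem}

\begin{proof}[{\bf Proof.}]
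Split $\psi^\Lambda(s)=\psi_++\psi_-$ according to the sign of $E$. Then
\begin{equation*}
J_s^\Lambda(\Upsilon)=\|\psi_+\Upsilon\|^2-\|\psi_-^*\Upsilon\|^2+2\Re(\Upsilon,\psi_-^*\psi_+\Upsilon)\;.
\end{equation*}
Both $\|\psi_+\Upsilon\|$ and $\|\psi_-^*\Upsilon\|$ are at most $\int\|\beta(E)\Upsilon\|dE$. The operator $\psi_-^*\psi_+$ is an integral of $\beta(E)\beta(E')$ over $E<0<E'$. In the region $|E|<|E'|$ we integrate over $E$ first, and obtain an operator of norm at most $|E'|^{1/2}$ acting on $\beta(E')\Upsilon$. In the other region we anticommute and do the same. Hence $\|\psi_-^*\psi_+\Upsilon\|\le\int|E|^{1/2}\|\beta(E)\Upsilon\|dE$, and altogether
\begin{equation*}
|J_s^\Lambda(\Upsilon)|\le C\|\Upsilon\|_*^2\;,
\end{equation*}
uniformly in $s$ and $\Lambda$. By (\ref{star}) we may replace $\Psi_\eps$ by $\Psi$. But
\begin{equation*}
J_s^\Lambda(\Psi)=\frac1{2\pi}\int_\Lambda\int_\Lambda\e^{-\i(E-E')s}(S\rho S^*-\rho)_{jj}(E,E')\,dE\,dE'\;.
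\end{equation*}
By Lemma~\ref{app} the kernel is integrable. As $\Lambda\uparrow\R$ the integral converges, uniformly in $s$, to the value of (\ref{tk}) on the diagonal.
\end{proof}

\begin{proof}[{\bf Proof} {\rm of Theorem~\ref{cur}.}]
{\it The identity.} Consider the pair of vectors $v^\eps(s)=(v_1,v^\eps_2(s))$, with
\begin{equation*}
v_1=\int_Ba_j(E)\Omega\,dE\;,\qquad v_2^\eps(s)=\pi_s(\dk_j^\eps)\Omega\;.
\end{equation*}
Write $v^\eps(s)=\int\e^{-\i\nu s}\hat v^\eps(d\nu)$, where the measure $\hat v^\eps$ consists of an atom at $0$ and an integrable density. For a row $L(E)$ of two bounded functions set
\begin{equation*}
[L](t)=\int\e^{\i t(H_0-\eps\nu)}L(\eps\nu-H_0)\,\hat v^\eps(d\nu)\;.
\end{equation*}
We need the rows
\begin{equation*}
L_x=(\phi_x,\zeta^x)\;,\qquad\Lin=(1,0)\;,\qquad\Lout=(1,2\pi\i g)\;.
\end{equation*}
The vector $a_j(E)\Omega$ has energy $-E$, and $d_j(t)\Omega=\e^{\i tH_0}v_2^\eps(\eps t)$. So (\ref{lead}) and (\ref{lap}) give $a_{j,x}(t)\Omega=[L_x](t)$ for all $x\ge0$. Similarly, let $f$ be $\e^{\i Et}1_B(E)$ in the $j$-th component. Then $\varphi_f\in L^1$, and (\ref{inout}) gives $a(f)\Omega=[\Lin](t)$ and $\Sb_\eps^*a(f)\Sb_\eps\Omega=[\Lout](t)$. For $s=\eps t$ we have $\Db_\eps^*a(f)\Db_\eps=\sqrt{2\pi\eps}\,\psi^{B/\eps}(s)$, and hence
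\begin{equation*}
\|[\Lout](t)\|^2-\|[\Lin](t)\|^2=2\pi\eps\,J_s^{B/\eps}(\Psi_\eps)\;.
\end{equation*}
On the other hand $\langle I\rangle_j=\i([L_{x+1}],[L_x])-\i([L_x],[L_{x+1}])$. Subtracting, we find
\begin{multline}\label{exact}
\eps^{-1}\langle I\rangle_j(s,x,\eps)=J_s^{B/\eps}(\Psi_\eps)\\
+\iint\e^{\i(\nu-\nu')s}\bigl(\hat v^\eps(d\nu),\,\eps^{-1}\Delta_x(\eps\nu-H_0,\eps\nu'-H_0)\,\hat v^\eps(d\nu')\bigr)\;,
\end{multline}
with the $2\times2$ matrix
\begin{multline*}
\Delta_x(E,E')=\i\bigl(L_{x+1}(E)^*L_x(E')-L_x(E)^*L_{x+1}(E')\bigr)\\
-\frac1{2\pi}\bigl(\Lout(E)^*\Lout(E')-\Lin^*\Lin\bigr)\;.
\end{multline*}

If $E$ and $E'$ lie outside $B$, the only nonzero entry of $\Delta_x$ is the lower right one, which is $\i(\zeta(E)-\zeta(E'))\zeta(E)^x\zeta(E')^x$. Inside $B$ we have $2\pi\i gL_x=\e^{\i kx}\Lout-\e^{-\i kx}\Lin$. For $E,E'$ inside $B$ this leads to
\begin{multline}\label{Delta}
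\Delta_x(E,E')=\Bigl(\mathsf p-\frac1{2\pi}\Bigr)\Lout(E)^*\Lout(E')-\Bigl(\bar{\mathsf p}-\frac1{2\pi}\Bigr)\Lin^*\Lin\\
+\mathsf q\,\Lin^*\Lout(E')-\bar{\mathsf q}\,\Lout(E)^*\Lin\;,
\end{multline}
where
\begin{equation*}
\mathsf p=\frac{\sin\frac{k+k'}2\;\e^{\i(k'-k)(x+1/2)}}{2\pi\sqrt{\sin k\sin k'}}\;,\qquad
\mathsf q=\frac{\sin\frac{k-k'}2\;\e^{\i(k+k')(x+1/2)}}{2\pi\sqrt{\sin k\sin k'}}\;.
\end{equation*}
In both cases $\Delta_x(E,E)=0$.\\

{\it The limit $\eps\to0$.} The functions $\phi_x$ and $\zeta^x$ are bounded and absolutely continuous on $\R$, with integrable derivatives. Let $\Delta_x'(E)$ be the derivative of $\Delta_x(E,E')$ in $E'$ at $E'=E$. Since $\Delta_x$ vanishes on the diagonal,
\begin{equation}\label{L1}
\eps^{-1}\Delta_x(E+\eps\nu,E+\eps\nu')\to(\nu'-\nu)\Delta_x'(E)\qquad\mbox{in }L^1(dE)\;,
\end{equation}
and the $L^1$ norm of the left side is at most $C_x|\nu-\nu'|$.

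Convergence in $L^1$ suffices because our vectors have bounded spectral densities. Let $\dn v\dn^2$ be the supremum of the density of the spectral measure of $H_0$ in $v$. Then
\begin{equation}\label{dens}
|(v,\chi(-H_0)v')|\le\|\chi\|_1\dn v\dn\,\dn v'\dn\;,
\end{equation}
which also gives a meaning to the left side for unbounded $\chi\in L^1$. We have $\dn v_1\dn\le1$, and $\dn M_w\Omega\dn\le C|w|$ by (\ref{smooth}). So Prop.~\ref{kernels} implies that, in the norm $\dn\cdot\dn$, the atom of $\hat v^\eps$ converges, and that the density of $\hat v^\eps$ is $O((1+|\nu|)^{-3})$ and converges. By dominated convergence the last term in (\ref{exact}) tends, uniformly in $s$, to
\begin{equation*}
\iint\e^{\i(\nu-\nu')s}(\nu'-\nu)\bigl(\hat v^0(d\nu),\Delta_x'(-H_0)\hat v^0(d\nu')\bigr)=\dot{\mathcal Q}_{j,x}(s)\;,
\end{equation*}
where
\begin{equation*}
\mathcal Q_{j,x}(s)=\bigl(v^0(s),\i\Delta_x'(-H_0)v^0(s)\bigr)\;.
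\end{equation*}
By (\ref{series}), $v_2^0(s)=\gamma_{s,-}^{-1}(d_j)\Omega$ depends only on $H(s)$. Together with Lemma~\ref{flux} this proves the first half of (\ref{curlim}).\\

{\it The limit $x\to\infty$.} Outside $B$ the nonzero entry of $\i\Delta_x'$ is $\zeta'\zeta^{2x}$, where $\zeta'=d\zeta/dE$. Inside $B$, from (\ref{Delta}) and $dE=2\sin k\,dk$,
\begin{equation*}
\i\Delta_x'=-\frac{2x+1}{8\pi\sin k}\bigl(\Lout^*\Lout+\Lin^*\Lin\bigr)
+\frac1{4\pi\sin^2k}\Im\bigl(\e^{\i k(2x+1)}\Lin^*\Lout\bigr)\;.
\end{equation*}
Let $f$ be smooth, supported inside $B$, and placed in the $j$-th component. The frozen version of (\ref{inout}) reads
\begin{equation*}
\sigma_s(a(f))\Omega=(\bar f\Lout)(-H_0)\,v^0(s)\;,\qquad a(f)\Omega=(\bar f\Lin)(-H_0)\,v^0(s)\;.
\end{equation*}
Only $E<0$ contributes. There $a^*(f)\Omega=0$, so that $\omega_F(a^*(f)\sigma_s(a(f')))$ equals the anticommutator (\ref{elastic}). By Prop.~\ref{exist}(c), the spectral densities of $\Lout^*\Lout$, $\Lin^*\Lin$ and $\Lin^*\Lout$ in $v^0(s)$ are therefore $1$, $1$ and $S_{jj}(s,E)$. With (\ref{frozenS}), and with $k_F$ the value of $k$ at $E=0$, we obtain
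\begin{equation*}
\mathcal Q_{j,x}(s)=C_x-\frac1\pi\Re\int_0^{k_F}\e^{\i k(2x+1)}G_{jj}(s,E)\,dk
+\bigl(v_2^0(s),(1_{\R\setminus B}\,\zeta'\zeta^{2x})(-H_0)\,v_2^0(s)\bigr)\;,
\end{equation*}
where $C_x$ does not depend on $s$. The functions $\partial_sG(s,\cdot)$ form a compact subset of $C(B)$. So the derivative of the integral tends to zero uniformly in $s$, by the Riemann-Lebesgue lemma. By (\ref{dens}) the derivative of the last term is at most $C\int_{\R\setminus B}|\zeta'||\zeta|^{2x}dE=2C/(2x+1)$.
\end{proof}

\appendix
\section{Appendix. The state $\Gamma(S)\Omega$}

We collect the facts about the limiting state that were used above. They are essentially known, see \cite{PS,AEGS2,ABGK}, and we include the short proofs. Let $S(s)$ be smooth, unitary, and equal to $S(0)$ outside $[0,1]$. Let $\hat S$ be the Fourier transform of $S(s)-S(0)$, a Schwartz function. Then $(Sf)(E)=S(0)f(E)+\int\hat S(E-E')f(E')dE'$. We set $\rho_S=S\rho S^*$ and let $\Pi_j$ project onto the $j$-th component.

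\begin{lem}\label{app}
The operators $[S,\rho]$ and $\rho_S-\rho$ are trace class. The kernel of $\rho_S-\rho$ in the energy variables is integrable over $\R^2$. Its kernel in the epoch variables is
\begin{equation}\label{tk}
\frac{\i}{2\pi}\,\frac{S(s)S(s')^*-1}{s-s'}\;.
\end{equation}
\end{lem}

\begin{proof}[{\bf Proof.}]
The kernel of $[S,\rho]$ is $\pm\hat S(E-E')$ on the two quadrants $EE'<0$, and zero elsewhere. On each quadrant it is the restriction of a Schwartz function on $\R^2$. So it is integrable and defines a trace class operator. Both properties pass to $\rho_S-\rho=[S,\rho]S^*$, since $S^*$ is convolution with a finite measure. Finally, $\rho$ has kernel $(\i/2\pi)(s-s'+\i0)^{-1}$ in the epoch variables.
\end{proof}

\begin{lem}\label{app2}
In the state $\Psi=\Gamma(S)\Omega$ the charges have the generating function (\ref{det}), $Q_j$ has the mean and the variance (\ref{meanvar}), and the expectation of $H_{0j}$ is the right side of (\ref{diss}).
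\end{lem}

\begin{proof}[{\bf Proof.}]
The state is gauge invariant and quasi-free, with one-particle density matrix $\rho_S$. Take finite rank projections $\Pi\uparrow1$ which commute with $\rho$ and with all $\Pi_j$. Let $Q_j^\Pi$ be the charge carried by the modes in the range of $\Pi$. Then $\exp(\i\sum\theta_jQ_j^\Pi)$ converges strongly to $\exp(\i\sum\theta_jQ_j)$. Its expectation is a product of determinants on the range of $\Pi$,
\begin{equation*}
\det\bigl(1+(\e^{\i\theta}-1)\Pi\rho_S\Pi\bigr)\det\bigl(\e^{-\i\theta\rho}\bigr)
=\det\bigl(1+\Pi(\e^{\i\theta}-1)(\rho_S-\rho)\e^{-\i\theta\rho}\Pi\bigr)\;,
\end{equation*}
where we used $1+(\e^{\i\theta}-1)\rho=\e^{\i\theta\rho}$. By Lemma~\ref{app} this converges to (\ref{det}).

By Wick's theorem the variance of $Q_j$ is $\tr(\rho_S\Pi_j(1-\rho_S)\Pi_j)$, which is half the squared Hilbert-Schmidt norm of $[\rho_S-\rho,\Pi_j]$. We compute this norm from (\ref{tk}), using that $\tr|[V,\Pi_j]|^2=2(1-|V_{jj}|^2)$ for a unitary matrix $V$. This gives the second expression in (\ref{meanvar}).

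Finally, $\|\beta_j(E)\Psi\|^2$ is the integral of $(\hat S\hat S^*)_{jj}(\nu)$ over $\nu>E$ if $E>0$, and over $\nu<E$ if $E<0$. The expectations of $Q_j$ and $H_{0j}$ are thus $\int\nu(\hat S\hat S^*)_{jj}d\nu$ and $\frac12\int\nu^2(\hat S\hat S^*)_{jj}d\nu$. The remaining claims follow from Plancherel's theorem and $\int\dot S\,ds=0$.
\end{proof}

\end{document}
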